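\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pb}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Gross's theorem for quantum Markov semigroups]
{Gross's theorem and sharp Stroock--Varopoulos inequalities for quantum Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a logarithmic Sobolev inequality implies hypercontractivity for every Markov semigroup on a von Neumann algebra with a faithful normal invariant state. This removes the $L_p$-regularity hypothesis of Olkiewicz and Zegarlinski. We also find the best constant in the Stroock--Varopoulos inequality, which compares the Dirichlet forms on $L_p$ and on $L_2$. It is $\sin(\pi/p)$ for KMS-symmetric semigroups and $\tan(\pi/(2\max(p,p')))$ in general. For $p\ne2$ both are smaller than in the commutative case, so both parts of the regularity conjecture of Kastoryano and Temme are false. The inequalities come from a positive harmonic function on a strip. The extremal examples are built on a matricial version of the generalized circular systems used in the operator space Grothendieck theorem. As an application we obtain the optimal rate of entropy decay implied by a logarithmic Sobolev inequality.
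\end{abstract}

\setcounter{section}{-1}
\maketitle

\noindent{\bf Plan:}
\begin{itemize}
\item[0.] Introduction
\item[1.] Preliminaries
\item[2.] A harmonic function attached to a Markov map
\item[3.] Matricial circular systems
\item[4.] Proof of Theorem \ref{SV}
\item[5.] Proof of Theorem \ref{Gross}
\item[6.] Applications
\end{itemize}

\section{Introduction}

Gross's theorem \cite{gross} says that a logarithmic Sobolev inequality forces hypercontractivity. Let $T_t=e^{-tL}$ be a symmetric Markov semigroup on a probability space, and assume that $\alpha\int f\log f\le\la f^{1/2},Lf^{1/2}\ra$ for all probability densities $f$. Then $T_t$ is a contraction from $L_p$ to $L_q$ as soon as $4\alpha t\ge\log\frac{q-1}{p-1}$. The hypothesis concerns only $L_2$. It is carried to $L_p$ by the Stroock--Varopoulos inequality
\begin{equation}\label{strong}
\la f^{1/p'},Lf^{1/p}\ra\ge\frac4{pp'}\,\la f^{1/2},Lf^{1/2}\ra ,
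\end{equation}
where $p'$ is the index conjugate to $p$. Without symmetry one still has
\begin{equation}\label{weak}
\la f^{1/p'},Lf^{1/p}\ra\ge\frac2{p^*}\,\la f^{1/2},Lf^{1/2}\ra,\qquad p^*=\max(p,p'),
\end{equation}
and Gross's theorem holds with a longer time. We refer to \cite{dsc} for these facts.

The noncommutative theory for non-tracial states was founded by Olkiewicz and Zegarlinski \cite{oz}. They proved Gross's theorem under the assumption that an inequality of the above type holds, a property which they called $L_p$-regularity. Kastoryano and Temme \cite{kt} named the analogues of \eqref{strong} and \eqref{weak} strong and weak regularity, and verified them for unital and for Davies generators. They conjectured that on a matrix algebra every primitive generator is weakly regular, and every reversible (that is, KMS-symmetric) one is strongly regular. Strong regularity was later established for GNS-symmetric semigroups by Bardet \cite{bardet} and by Beigi, Datta and Rouz\'e \cite{bdr}. Such semigroups commute with the modular group, and the proofs depend on this. To our knowledge, both the conjecture and Gross's theorem have remained open without such an assumption.

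We settle the two questions. Some notation is needed first; details are in the next section. Let $M$ be a von Neumann algebra with a faithful normal state $\f$ of density $D\in L_1(M)$, and put $\|x\|_{p,\f}=\|D^{1/2p}xD^{1/2p}\|_p$. A normal unital positive map $\Phi$ on $M$ which preserves $\f$ induces a contraction $\Phi_p$ on $L_p(M)$. For positive $\rho\in L_1(M)$ set
$$\E_p^\Phi(\rho)=\tr\big(\rho^{1/p'}(\rho^{1/p}-\Phi_p(\rho^{1/p}))\big).$$
For a semigroup $e^{-tL}$ on a matrix algebra, $\E_p^L$ is defined in the same way with $L$ in place of $I-\Phi$. It is the analogue of the left side of \eqref{strong}.

\begin{thm}\label{SV}
Let $\Phi$ be a normal unital positive map on $M$ with $\f\circ\Phi=\f$. Let $1<p<\infty$ and $\rho\in L_1(M)_+$.
\begin{enumerate}[{\rm i)}]
\item We have
$$\E_p^\Phi(\rho)\ge\tan\Big(\frac{\pi}{2p^*}\Big)\,\E_2^\Phi(\rho).$$
\item If $\Phi$ is KMS-symmetric, then
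$$\E_p^\Phi(\rho)\ge\sin\Big(\frac\pi p\Big)\,\E_2^\Phi(\rho).$$
\item The same inequalities hold for generators of Markov semigroups on matrix algebras. For every $p$ both constants are optimal, even among primitive semigroups.
\end{enumerate}
\end{thm}

For $p\ne2$ these constants are strictly smaller than those of \eqref{weak} and \eqref{strong}. Hence both parts of the conjecture fail. Nevertheless, Gross's theorem is true in full generality. Let $S(\rho)$ be the entropy of a state $\rho$ relative to $\f$, and let $-L_2$ be the generator on $L_2(M)$ of a Markov semigroup $(T_t)$. We say that $(T_t)$ satisfies ${\rm LS}(\alpha)$ if
$$\alpha S(\xi^2)\le\tr(\xi\,L_2\xi)$$
for every positive unit vector $\xi$ in the domain of $L_2$.

\begin{thm}\label{Gross}
Let $(T_t)$ be a Markov semigroup on $(M,\f)$ satisfying ${\rm LS}(\alpha)$ with $\alpha>0$. For $0<s<1$ put
$$c(s)=\begin{cases}\sin\pi s&\text{if the semigroup is KMS-symmetric,}\\ 2\min(s,1-s)&\text{in general.}\end{cases}$$
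Then for $1<p\le q<\infty$
\begin{equation}\label{HC}
\|T_tx\|_{q,\f}\le\|x\|_{p,\f}\quad(x\in M)\qquad\text{whenever}\quad\alpha t\ge\int_{1/q}^{1/p}\frac{ds}{c(s)}\,.
\end{equation}
Conversely, on a matrix algebra \eqref{HC} implies ${\rm LS}(\alpha)$.

Moreover, $c$ is optimal in both cases: a continuous positive function which can replace $c$ for all primitive semigroups of the given class on matrix algebras is everywhere at most $c$.
\end{thm}

In the general case the time in \eqref{HC} is the one that \eqref{weak} would give, although \eqref{weak} is false. In the symmetric case the condition reads
$$\pi\alpha t\ge\log\frac{\tan(\pi/2p)}{\tan(\pi/2q)}\,,$$
and it cannot be replaced by Gross's condition.

The extremal examples draw on Xu's proof of the operator space Grothendieck theorem for noncommutative $L_p$-spaces \cite{xu}, which builds on the work of Pisier and Shlyakhtenko \cite{ps}. There a map is tested on a generalized circular system $(g_k)$. This is a family of eigenoperators of the modular group, with freely chosen weights $\lambda_k$, such that
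\begin{equation}\label{circ}
\tr(g_j^*D^\eta g_kD^{1-\eta})=\delta_{jk}\,\lambda_k^{1-2\eta},\qquad0\le\eta\le1 .
\end{equation}
One moves from one exponent to another by multiplying on both sides by a power of $D$. An $L_p$ question thus becomes a question on two weighted Hilbert spaces, a row and a column.

A similar two-sided multiplication, with complex powers, appears in section \ref{harm}. It shows that $1/p\mapsto\E_p^\Phi(\rho)$ extends to a nonnegative harmonic function on a strip, to which Harnack's inequality applies. The restriction of this function to the real axis was already considered in \cite{kt}, and its complex extension is close to Beigi's proof of the data processing inequality \cite{beigi}. We use the weighted systems in section \ref{model}. An operator which is accretive for both the row and the column weights produces a Markov semigroup, and Toeplitz operators then realize enough harmonic functions to show that nothing was lost. Since the conjecture concerns matrices, we replace the free system by matrix units satisfying \eqref{circ}. Only second order expansions on their span are needed, and not the Khintchine inequalities of \cite{xu}.

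Sections \ref{pfSV} and \ref{pfGross} contain the proofs of the two theorems. In the last section we show that, on matrix algebras, ${\rm LS}(\alpha)$ implies decay of the relative entropy at rate $2\alpha$, and at rate $\pi\alpha$ under KMS symmetry. Both rates are optimal. We also show that this decay can be destroyed by tensoring with $M_2$.

\section{Preliminaries}

\noindent{\bf 1.1.} {\it Noncommutative $L_p$-spaces.}

\smallskip
We use Haagerup's spaces $L_p(M)$ and their trace functional $\tr$; see \cite{terp} and \cite[section 1]{xu}. They consist of measurable operators affiliated with a crossed product of $M$, which contains the unitaries $D^{it}$. Normal states are identified with their densities. On a matrix algebra, $\tr$ is the usual trace $\Tr$. We need the following standard facts.
\begin{enumerate}[(a)]
\item On $L_p(M)$, $p<\infty$, the norm topology is the topology of convergence in measure. For positive measurable $h$ and $\re z>0$, the operator $h^z$ is continuous in measure as a function of $z$ \cite{terp} and as a function of $h$ \cite{tikh}.
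\item $D^{1/p}M$ is dense in $L_p(M)$, and $D^{1/2p}M_+D^{1/2p}$ is dense in $L_p(M)_+$ \cite[Lemma 1.1]{jx}.
\item If $C^{-1}D\le\rho\le CD$, there is a holomorphic function $v:\{0<\re z<1/2\}\to M$ with $\rho^z=v(z)D^z$. It is the analytic continuation of Connes' cocycle \cite[section VIII.3]{tak}.
\item For $x\in M$ we have $\|x\|_{p,\f}\le\|x\|$, and $s\mapsto\|x\|_{1/s,\f}$ is log-convex, hence continuous, on $(0,1)$ \cite{kosaki}.
\end{enumerate}

\medskip\noindent{\bf 1.2.} {\it Markov maps and semigroups.}

\smallskip
Let $\Phi$ be normal, unital, positive and $\f$-preserving. By \cite[Theorem 5.1]{hjx}, the formula
$$\Phi_p(D^{1/2p}xD^{1/2p})=D^{1/2p}\Phi(x)D^{1/2p}$$
defines a positive contraction on $L_p(M)$. It is completely positive if $\Phi$ is. We call $\Phi$ {\it KMS-symmetric} if
$$\tr(D^{1/2}xD^{1/2}\Phi(y))=\tr(D^{1/2}\Phi(x)D^{1/2}y),\qquad x,y\in M.$$
Equivalently, $\Phi_2$ is selfadjoint.

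A {\it Markov semigroup} is a weak* continuous semigroup $T_t=e^{-tL}$ of normal unital completely positive $\f$-preserving maps. It is {\it primitive} if it fixes only the scalars. Its extensions to $L_p(M)$, $p<\infty$, are strongly continuous. The maps
$$\Phi^\lambda=\lambda\int_0^\infty e^{-\lambda t}T_t\,dt,\qquad\lambda>0,$$
are again normal, unital, completely positive and $\f$-preserving, and they are KMS-symmetric if the $T_t$ are. They take values in the domain of $L$. For $x$ in this domain, $\lambda(x-\Phi^\lambda x)\to Lx$ in the weak* topology as $\lambda\to\infty$.

\medskip\noindent{\bf 1.3.} {\it Relative entropy.}

\smallskip
For a normal state $\rho$ let $S(\rho)=-\la\rho^{1/2},(\log\Delta)\rho^{1/2}\ra$, where $\Delta$ is the relative modular operator of $\f$ and $\rho$; see \cite{op}. The function $S$ is lower semicontinuous and invariant under the modular group of $\f$. Since $r^\theta\ge1+\theta\log r$,
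\begin{equation}\label{petz}
\tr(\rho^{1-\theta}D^\theta)=\la\rho^{1/2},\Delta^\theta\rho^{1/2}\ra\ge1-\theta S(\rho),\qquad0<\theta<1.
\end{equation}

\medskip\noindent{\bf 1.4.} {\it Matrix algebras.}

\smallskip
Here $S(\rho)=\Tr\rho(\log\rho-\log D)$. Write $\LL=L_2$, so that $\LL(x)=D^{1/4}L(D^{-1/4}xD^{-1/4})D^{1/4}$. For a faithful state $\rho$,
\begin{equation}\label{form}
\E^L_{1/s}(\rho)=\Tr\big(y(1-s)\,\LL y(s)\big),\qquad y(s)=D^{1/4-s/2}\rho^sD^{1/4-s/2}.
\end{equation}
This is an entire function of $s$ which vanishes at $0$. Its derivative at $0$ is the {\it entropy production}
$$I(\rho)=\Tr\big(\rho\,L(\log\rho-\log D)\big)=-\frac d{dt}S(T_{t*}\rho)\Big|_{t=0},$$
where $T_{t*}$ is the adjoint of $T_t$ with respect to $\Tr$. The condition ${\rm LS}(\alpha)$ means $\alpha S\le\E_2^L$. If $\alpha>0$, it implies primitivity: for a selfadjoint fixed point $x$ and small $\e$, apply it to the normalization of $\xi=D^{1/4}(1+\e x)D^{1/4}$.

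The next lemma reduces to a scalar inequality by the device of Nussbaum and Szko\l a \cite{ns}.

\begin{lem}\label{hell}
There is an absolute constant $C$ such that for every state $\rho$ on a matrix algebra
$$S(\rho)\le\Tr\big[(\rho^{1/2}-D^{1/2})^2(C-\log D)\big].$$
\end{lem}

\begin{proof}
The function $(r\log r-r+1)(\sqrt r-1)^{-2}-\log^+r$ extends continuously to $[0,\infty)$ and tends to $-1$ at infinity. Let $C>0$ be an upper bound for it. Let $(u_i)$ and $(v_j)$ be orthonormal eigenbases of $\rho$ and $D$, with eigenvalues $p_i$ and $d_j$. Since $\log^+(p_i/d_j)\le-\log d_j$,
\begin{align*}
S(\rho)&=\sum_{i,j}|\la u_i,v_j\ra|^2\Big(p_i\log\frac{p_i}{d_j}-p_i+d_j\Big)\\
&\le\sum_{i,j}|\la u_i,v_j\ra|^2(\sqrt{p_i}-\sqrt{d_j})^2(C-\log d_j).
\end{align*}
The last sum is the required trace.
\end{proof}

\section{A harmonic function attached to a Markov map}\label{harm}

Fix a normal state $\rho$ and a map $\Phi$ as in Theorem \ref{SV}. Let $\Sigma=\{0<\re z<1\}$. For $z=s+it\in\Sigma$ put
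$$\xi(z)=D^{-it/2}\rho^zD^{-it/2}.$$
The imaginary exponents add up to zero, so $\xi(z)\in L_{1/s}(M)$. With $\rho_t=D^{it/2}\rho D^{-it/2}$ we have
\begin{equation}\label{modulus}
|\xi(z)|=\rho_t^{\,s},\qquad|\xi(z)^*|=\rho_{-t}^{\,s}.
\end{equation}
In particular, $\xi(z)$ has norm one. Define
$$F(z)=\tr\big(\xi(1-z)\,\Phi_{1/s}(\xi(z))\big),\qquad u(z)=1-\re F(z).$$
Note that $u(s)=\E^\Phi_{1/s}(\rho)$ for real $s$.

\begin{prop}\label{holo}
The function $F$ is holomorphic on $\Sigma$ and $|F|\le1$. Thus $u$ is harmonic, bounded and nonnegative. If $\Phi$ is KMS-symmetric, then $F(1-z)=F(z)$.
\end{prop}

\begin{proof}
The bound follows from H\"older's inequality, because $\Phi_{1/s}$ is a contraction. Assume first that $C^{-1}D\le\rho\le CD$, and take $v$ as in 1.1(c). The function $w(z)=v(\bar z/2)^*v(z/2)$ is holomorphic from $\Sigma$ to $M$, and $\rho^z=D^{z/2}w(z)D^{z/2}$. Hence $\xi(z)=D^{s/2}w(z)D^{s/2}$ and
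$$F(z)=\tr\big(D^{1/2}w(1-z)D^{1/2}\,\Phi(w(z))\big).$$
Both the holomorphy and the symmetry can be read from this formula.

By 1.1(b), an arbitrary $\rho$ is a norm limit of such states. By 1.1(a), the corresponding elements $\xi(z)$ converge in $L_{1/s}(M)$ for each $z$. So $F$ is a pointwise limit of uniformly bounded holomorphic functions, and the two properties pass to the limit.
\end{proof}

On the middle line of the strip, $u$ dominates the $L_2$ form of the rotated states. This is why Theorem \ref{Gross} is better than what Theorem \ref{SV}, i) would give.

\begin{lem}\label{middle}
If $\Phi$ is completely positive, then for all real $t$
$$u(1/2+it)\ge\tfrac12\big(\E_2^\Phi(\rho_t)+\E_2^\Phi(\rho_{-t})\big).$$
\end{lem}

\begin{proof}
Let $\xi=\xi(1/2+it)$. Then $\xi(1/2-it)=\xi^*$, so $u(1/2+it)=1-\re\tr(\xi^*\Phi_2\xi)$. The matrices
$$\begin{pmatrix}|\xi^*|&-\xi\\-\xi^*&|\xi|\end{pmatrix}\quad\text{and}\quad
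\begin{pmatrix}\Phi_2|\xi^*|&\Phi_2\xi\\\Phi_2\xi^*&\Phi_2|\xi|\end{pmatrix}$$
are positive. The trace of their product is therefore nonnegative, that is,
$$2\re\tr(\xi^*\Phi_2\xi)\le\tr(|\xi|\,\Phi_2|\xi|)+\tr(|\xi^*|\,\Phi_2|\xi^*|).$$
We conclude by \eqref{modulus}.
\end{proof}

\section{Matricial circular systems}\label{model}

This section provides all the extremal examples. Call a function $a$ {\it admissible} if it has the following properties:
\begin{itemize}
\item $a$ is holomorphic near $\overline\Sigma$ and has period $2\pi i/\kappa$ for some $\kappa>0$;
\item $a$ is real on $[0,1]$, and $\re a\ge0$ on $\overline\Sigma$;
\item $m(a)=\min_t\re a(1/2+it)$ is positive.
\end{itemize}

\begin{prop}\label{examples}
Let $a$ be admissible. For each $n$ there are a Markov semigroup on $M_{n+1}$, with generator $-L$ and best logarithmic Sobolev constant $\alpha_n$, and a curve of faithful states $\rho_\e$, with the following properties. Here ${\rm Lim}$ stands for $\lim_{n\to\infty}\lim_{\e\to0}$.
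\begin{enumerate}[{\rm i)}]
\item If $a(1-z)=a(z)$, the semigroups are KMS-symmetric.
\item $\liminf n^{3/2}\alpha_n\ge2m(a)$. In particular, the semigroups are primitive for large $n$.
\item ${\rm Lim}\ \e^{-2}n^{-3/2}S(\rho_\e)=1$, and ${\rm Lim}\ \e^{-2}\E^L_{1/s}(\rho_\e)=2a(s)$ for $0<s<1$.
\item If $a(0)=0$, then ${\rm Lim}\ \e^{-2}I(\rho_\e)=2a'(0)$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it The weights.} Write $\mathbb C^{n+1}=\mathbb Ce_0\oplus\mathbb C^n$. Matrices on $\mathbb C^n$ are extended by zero when necessary. Put
$$\omega_k=n^{3/2}+2\kappa k,\qquad W={\rm diag}(\omega_1,\dots,\omega_n),\qquad D=Z^{-1}(1\oplus e^{-W}),$$
where $Z=1+\Tr e^{-W}$ tends to $1$. The matrices $g_k=Z^{1/2}e^{\omega_k/4}e_{k0}$ satisfy \eqref{circ} with $\lambda_k=e^{\omega_k/2}$.

Expand $a$ in a Fourier series:
$$a(z)=\sum_{m\in\mathbb Z}a_me^{\kappa m(1/2-z)}.$$
The $a_m$ are real, and $a_me^{\kappa|m|/2}$ decreases exponentially in $|m|$. Let
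$$A=(a_{j-k})_{1\le j,k\le n},\qquad A_s=e^{(1/4-s/2)W}Ae^{-(1/4-s/2)W}\quad(0\le s\le1).$$
The entries of $A_s$ are $a_{j-k}e^{\kappa(j-k)(1/2-s)}$. So $A_s$ is a finite section of the Toeplitz operator with symbol $t\mapsto a(s+it)$. Consequently,
\begin{equation}\label{accr}
\|A_s\|\le\sup_{\overline\Sigma}|a|,\qquad A_s+A_s^*\ge0,\qquad A+A^*\ge2m(a).
\end{equation}
The cases $s=0$ and $s=1$ express accretivity for the two extreme weights in \eqref{circ}.

\smallskip
{\it The semigroup.} Define
\begin{align*}
B_0&=Ae^{-W/2}+e^{-W/2}A^*=e^{-W/4}(A_0+A_0^*)e^{-W/4},\\
B_1&=A^*e^{-W/2}+e^{-W/2}A=e^{-W/4}(A_1+A_1^*)e^{-W/4},
\end{align*}
and $\mu=\Tr(Ae^{-W})$. By \eqref{accr}, $B_0$ and $B_1$ are positive. Moreover,
$$2\mu=\Tr(B_0e^{-W/2})=\Tr(B_1e^{-W/2})\ge0.$$
As $n\to\infty$, the number $\mu$ and the Hilbert--Schmidt norms of $B_0,B_1$ are $O(ne^{-n^{3/2}/2})$. With $\hat A=\mu\oplus A$, set
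\begin{equation}\label{gen}
\LL(x)=\hat Ax+x\hat A^*-\Tr(B_1x)\,e_{00}-x_{00}B_0,\qquad x\in M_{n+1}.
\end{equation}
The two subtracted terms are completely positive maps. Hence $e^{-t\LL}$ is completely positive by Trotter's formula.

The definitions of $B_0$ and $\mu$ give $\LL(D^{1/2})=0$. The adjoint $\LL^*$ is obtained by replacing $A$ by $A^*$, which exchanges $B_0$ and $B_1$. So $\LL^*(D^{1/2})=0$ as well. Therefore
$$L(x)=D^{-1/4}\LL(D^{1/4}xD^{1/4})D^{-1/4}$$
defines a Markov semigroup $e^{-tL}$ with invariant state $D$. If $a(1-z)=a(z)$, then $a_m=a_{-m}$, so $A=A^*$ and $\LL=\LL^*$. This proves i).

\smallskip
{\it Proof of} ii). Take $n$ so large that $Z\le2$. Let $\rho$ be a state, and put $y=\rho^{1/2}-D^{1/2}$ and $b=\Tr((1-e_{00})y^2)$. Write $y=y_{00}e_{00}+y'$, so that $\|y'\|_2^2\le2b$. We have $\Tr(y(\rho^{1/2}+D^{1/2}))=0$. The matrix $\rho^{1/2}+D^{1/2}$ has Hilbert--Schmidt norm at most $2$, and its $(0,0)$ entry is at least $Z^{-1/2}$. Hence $|y_{00}|\le2Z^{1/2}\|y'\|_2$, and thus $\|y\|_2^2\le18b$.

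Since $D^{1/2}$ is annihilated by $\LL$ and $\LL^*$, \eqref{accr} and \eqref{gen} give
$$\E_2^L(\rho)=\Tr\big(y^2(\hat A+\hat A^*)\big)-y_{00}\Tr\big((B_0+B_1)y\big)\ge\big(2m(a)-18\|B_0+B_1\|_2\big)\,b.$$
On the other hand, $-\log D\le\log2+\omega_n(1-e_{00})$. So Lemma \ref{hell} gives
$$S(\rho)\le\big(\omega_n+18(C+\log2)\big)\,b.$$
As $\omega_n\sim n^{3/2}$, we get ii).

\smallskip
{\it Proof of} iii). Let $\zeta\in\mathbb R^n$ be the unit vector proportional to $\big(\sin\frac{\pi k}{n+1}\big)_{1\le k\le n}$. Put
$$Y=\zeta e_0^*-e_0\zeta^*,\qquad\rho_\e=e^{\e Y}De^{-\e Y}.$$
Then $\rho_\e^s=D^s+\e[Y,D^s]+O(\e^2)$. Hence the function $y(s)$ of \eqref{form} is
$$y(s)=D^{1/2}+\e Z^{-1/2}(\eta_se_0^*+e_0\eta_s^*)+O(\e^2),\qquad\eta_s=e^{(s/2-1/4)W}(1-e^{-sW})\zeta.$$
Its first order term lies in the span of the $g_k$ and $g_k^*$. On this span $\LL$ acts by $\LL(\eta e_0^*)=((A+\mu)\eta)e_0^*$ and by the adjoint formula. Using again $\LL(D^{1/2})=\LL^*(D^{1/2})=0$, we obtain
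\begin{equation}\label{hess}
\lim_{\e\to0}\e^{-2}\E^L_{1/s}(\rho_\e)=\frac2Z\,\big\la(1-e^{-(1-s)W})\zeta,\ (A_s+\mu)(1-e^{-sW})\zeta\big\ra.
\end{equation}
All the functions involved are entire in $(\e,s)$, so \eqref{hess} may be differentiated in $s$. Since $\rho_\e$ and $D$ have the same eigenvalues, we also have
$$S(\rho_\e)=\Tr((\rho_\e-D)W)=\e^2Z^{-1}\la\zeta,W(1-e^{-W})\zeta\ra+O(\e^3).$$
This gives the first limit in iii).

Extend $\zeta$ by zero to $\mathbb Z$, and let $r(m)=\sum_k\zeta_{k+m}\zeta_k$. We have $r(1)=\cos\frac\pi{n+1}$, so the shift moves $\zeta$ by at most $\pi/n$ in $\ell_2(\mathbb Z)$. Therefore $0\le1-r(m)\le\pi^2m^2/2n^2$. It follows that, uniformly for $0\le s\le1$,
\begin{equation}\label{fejer}
\la\zeta,A_s\zeta\ra=\sum_ma_me^{\kappa m(1/2-s)}r(m)=a(s)+O(n^{-2}).
\end{equation}
For fixed $0<s<1$, the matrices $e^{-sW}$ and $e^{-(1-s)W}$ tend to $0$ in norm. So \eqref{hess} and \eqref{fejer} give the second limit in iii).

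\smallskip
{\it Proof of} iv). Differentiating \eqref{hess} at $s=0$, we get
$$\lim_{\e\to0}\e^{-2}I(\rho_\e)=\frac2Z\big\la(1-e^{-W})\zeta,(A_0+\mu)W\zeta\big\ra=2\la\zeta,A_0W\zeta\ra+o(1).$$
The product $\zeta_{k+m}\zeta_k$ is invariant under $k\mapsto n+1-m-k$. Hence
$$\sum_k\zeta_{k+m}\,\omega_k\,\zeta_k=(\bar\omega-\kappa m)\,r(m),\qquad\bar\omega=n^{3/2}+\kappa(n+1).$$
Together with \eqref{fejer}, this yields
$$\la\zeta,A_0W\zeta\ra=\bar\omega\big(a(0)+O(n^{-2})\big)-\sum_m\kappa m\,a_me^{\kappa m/2}r(m).$$
If $a(0)=0$, the right side tends to $a'(0)$, because $\bar\omega=o(n^2)$.
\end{proof}

We shall apply the proposition to three families of functions. Let
$$\psi(z)=\frac12+\frac{\sinh\kappa(z-1/2)}{2\sinh(\kappa/2)}\,.$$
This entire function has period $2\pi i/\kappa$. It maps $\overline\Sigma$ into itself and the line $\re z=1/2$ into itself. It satisfies $\psi(0)=0$ and $\psi(1-z)=1-\psi(z)$. As $\kappa\to0$, $\psi(z)\to z$ locally uniformly. The functions
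\begin{equation}\label{three}
\sin\pi\psi,\qquad2\psi,\qquad\tan\beta\psi\quad(0<\beta<\pi/2)
\end{equation}
are therefore admissible and vanish at $0$. The first one is invariant under $z\mapsto1-z$, and the first two have $m(a)=a(1/2)=1$. Note also that $a(1-z)$ is admissible whenever $a$ is.

\section{Proof of Theorem \ref{SV}}\label{pfSV}

By homogeneity we may assume that $\rho$ is a state. Let $s=1/p$. The map
$$z\mapsto\tan\big(\tfrac\pi2(z-\tfrac12)\big)$$
is conformal from $\Sigma$ onto the unit disc. It sends $1/2$ to $0$ and turns $z\mapsto1-z$ into a change of sign. It sends $s$ to a point of modulus $r=\tan(\frac\pi4-\frac\pi{2p^*})$. We regard the functions $F$ and $u$ of section \ref{harm} as functions on the disc.

\smallskip
i) By Proposition \ref{holo} and Harnack's inequality,
$$\E_p^\Phi(\rho)\ge\frac{1-r}{1+r}\,\E_2^\Phi(\rho)=\tan\Big(\frac\pi{2p^*}\Big)\E_2^\Phi(\rho).$$

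ii) If $\Phi$ is KMS-symmetric, $F$ is even on the disc. It is then a holomorphic function of the square of the variable. Harnack's inequality in this new variable gives the constant
$$\frac{1-r^2}{1+r^2}=\cos\Big(\frac\pi2-\frac\pi{p^*}\Big)=\sin\frac\pi p\,.$$

iii) On a matrix algebra, $\E_p^L=\lim_{\lambda\to\infty}\lambda\E_p^{\Phi^\lambda}$. So both inequalities pass to generators.

By Proposition \ref{examples}, a constant valid for all primitive semigroups is at most $a(s)/a(1/2)$ for every admissible $a$. Take $a=\tan\beta\psi$ if $s\le1/2$, and its reflection if $s>1/2$. Letting $\kappa\to0$ and then $\beta\to\pi/2$, we get the bound $\tan(\pi/2p^*)$. In the KMS-symmetric case take $a=\sin\pi\psi$. Letting $\kappa\to0$, we get the bound $\sin(\pi/p)$. \qed

\section{Proof of Theorem \ref{Gross}}\label{pfGross}

We first transfer the logarithmic Sobolev inequality to every exponent.

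\begin{lem}\label{LSp}
Under the hypotheses of Theorem \ref{Gross}, for every normal state $\rho$ and $0<s<1$,
\begin{equation}\label{LSs}
\liminf_{\lambda\to\infty}\lambda\,\E^{\Phi^\lambda}_{1/s}(\rho)\ge\alpha\,c(s)\,S(\rho).
\end{equation}
\end{lem}

\begin{proof}
Let first $s=1/2$, and put $\xi=\rho^{1/2}$ and $\xi_\lambda=\Phi_2^\lambda\xi$. The vector $\xi_\lambda$ is positive, belongs to the domain of $L_2$, and tends to $\xi$. Since $\lambda(\xi-\xi_\lambda)=L_2\xi_\lambda$,
$$\lambda\E_2^{\Phi^\lambda}(\rho)=\tr(\xi_\lambda L_2\xi_\lambda)+\lambda\|\xi-\xi_\lambda\|_2^2\ge\alpha\|\xi_\lambda\|_2^2\,S\big(\xi_\lambda^2/\|\xi_\lambda\|_2^2\big).$$
So \eqref{LSs} follows from the lower semicontinuity of $S$. In the KMS-symmetric case, Theorem \ref{SV}, ii) then gives \eqref{LSs} for all $s$.

In the general case, let $u_\lambda$ be the harmonic function attached to $\rho$ and $\Phi^\lambda$. We have $S(\rho_t)=S(\rho)$ for all $t$. Hence Lemma \ref{middle} and the case $s=1/2$ give
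$$\liminf_{\lambda\to\infty}\lambda u_\lambda(1/2+it)\ge\alpha S(\rho),\qquad t\in\mathbb R.$$
Let $0<\eta<s<1/2$. On the strip $\eta\le\re z\le1/2$, the bounded harmonic function $u_\lambda$ is the Poisson integral of its boundary values. These are nonnegative, and the harmonic measure of the line $\re z=1/2$ seen from $s$ is $(s-\eta)/(1/2-\eta)$. By Fatou's lemma,
$$\liminf_{\lambda\to\infty}\lambda u_\lambda(s)\ge\frac{s-\eta}{1/2-\eta}\,\alpha S(\rho).$$
Now let $\eta\to0$. For $s>1/2$ use the other half of $\Sigma$.
\end{proof}

\noindent{\it Proof of \eqref{HC}.}
We follow Gross's argument, arranged so that no derivative of the norm with respect to $p$ is needed. Let $s(t)$ be the solution of
$$s'=-\alpha c(s),\qquad s(0)=1/p.$$
It stays in $(0,1)$, and it reaches $1/q$ at the smallest time allowed in \eqref{HC}. Since each $T_t$ is contractive for $\|\cdot\|_{q,\f}$, it suffices to consider that time.

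Let $x\ne0$ be a positive element of the domain of $L$. Put $x_t=T_tx$ and $N(t)=\|x_t\|_{1/s(t),\f}$. The map $t\mapsto x_t$ is Lipschitz in $M$, so $N$ is continuous by 1.1(d). We claim that $N$ is nonincreasing.

Fix $t>0$, and write $s=s(t)$ and $N=N(t)$. Define a state $\rho$ by $D^{s/2}x_tD^{s/2}=N\rho^s$. For $0\le\eta<1-s$ consider the normal positive functional
$$\chi_\eta(y)=\tr\big(\rho^{1-s-\eta}D^{(s+\eta)/2}yD^{(s+\eta)/2}\big),\qquad y\in M.$$
By H\"older's inequality, $|\chi_\eta(y)|\le\|y\|_{1/(s+\eta),\f}$. By 1.1(a), $\chi_\eta\to\chi_0$ in norm as $\eta\to0$. Lemma \ref{LSp} gives
\begin{equation}\label{dt}
\chi_0(Lx_t)=\lim_{\lambda\to\infty}\lambda\chi_0(x_t-\Phi^\lambda x_t)=N\lim_{\lambda\to\infty}\lambda\E_{1/s}^{\Phi^\lambda}(\rho)\ge N\alpha c(s)S(\rho).
\end{equation}
In particular, $S(\rho)$ is finite.

For $\eta>0$ the operator $h=D^{\eta/2}-\rho^{\eta/2}$ is selfadjoint, so $\tr(\rho^{1-s-\eta}h\rho^sh)\ge0$. Expanding this and using \eqref{petz}, we find
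\begin{equation}\label{ds}
\begin{split}
\chi_\eta(x_t)&=N\tr\big(\rho^{1-s-\eta}D^{\eta/2}\rho^sD^{\eta/2}\big)\\
&\ge N\big(2\tr(\rho^{1-\eta/2}D^{\eta/2})-1\big)\ge N\big(1-\eta S(\rho)\big).
\end{split}
\end{equation}
Now let $\delta\downarrow0$, and take $\eta=s(t-\delta)-s=\alpha c(s)\delta+o(\delta)$. The quotients $(x_{t-\delta}-x_t)/\delta$ are bounded in $M$ and converge to $Lx_t$ in the weak* topology. So \eqref{dt} and \eqref{ds} give
$$N(t-\delta)\ge\chi_\eta(x_{t-\delta})=\chi_\eta(x_t)+\delta\chi_0(Lx_t)+o(\delta)\ge N(t)+o(\delta).$$
Thus the upper left Dini derivative of the continuous function $N$ is everywhere nonpositive. This proves the claim, and hence \eqref{HC} for our $x$.

It remains to pass to arbitrary $x\in M$. By duality and 1.1(b),
$$\|y\|_{q,\f}=\sup\big\{|\tr(D^{1/2}vD^{1/2}y)|:\ v\in M,\ \|v\|_{q',\f}\le1\big\}.$$
So $\|\cdot\|_{q,\f}$ is lower semicontinuous with respect to $\|\cdot\|_{p,\f}$. Approximating $x$ by $\Phi^\lambda x$, we get \eqref{HC} for all $x\in M_+$. Next we use a $2\times2$ argument, as in \cite{aud}. For $y,z\in M$ the matrix
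$$\begin{pmatrix}T_t(yy^*)&T_t(yz^*)\\T_t(zy^*)&T_t(zz^*)\end{pmatrix}$$
is positive. Therefore
$$\|T_t(yz^*)\|_{q,\f}\le\|T_t(yy^*)\|_{q,\f}^{1/2}\,\|T_t(zz^*)\|_{q,\f}^{1/2}\le\|D^{1/2p}y\|_{2p}\,\|D^{1/2p}z\|_{2p}.$$
Every $h\in L_p(M)$ can be written as $h_1h_2^*$ with $\|h_1\|_{2p}\|h_2\|_{2p}=\|h\|_p$. Apply this to $h=D^{1/2p}xD^{1/2p}$, and approximate $h_1$ and $h_2$ by elements of $D^{1/2p}M$. Lower semicontinuity gives \eqref{HC} for $x$.

\medskip
\noindent{\it Proof of the converse and of the optimality.}
Suppose that a semigroup on a matrix algebra satisfies \eqref{HC} with a continuous positive function $\tilde c$ in place of $c$. Let $\rho$ be a faithful state, let $0<s<1$, and put $x=D^{-s/2}\rho^sD^{-s/2}$. Direct differentiation gives
$$\frac\partial{\partial\sigma}\|x\|_{1/\sigma,\f}\Big|_{\sigma=s}=-S(\rho),\qquad\frac\partial{\partial t}\|T_tx\|_{1/s,\f}\Big|_{t=0}=-\E^L_{1/s}(\rho).$$
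Differentiating \eqref{HC} at $t=0$ with $p=1/s$, we thus obtain
\begin{equation}\label{nec}
\alpha\,\tilde c(s)\,S(\rho)\le\E_{1/s}^L(\rho).
\end{equation}
For $\tilde c=c$ and $s=1/2$, this is ${\rm LS}(\alpha)$.

Now suppose that $\tilde c$ works for the semigroups of Proposition \ref{examples} with $\alpha=\alpha_n$. Applying \eqref{nec} to $\rho_\e$, we get $\tilde c(s)\le a(s)/m(a)$. In the KMS-symmetric case take $a=\sin\pi\psi$. In the general case take $a=2\psi$ and $a=2(1-\psi)$. Letting $\kappa\to0$, we conclude that $\tilde c\le c$. \qed

\section{Applications}

We begin with the conjecture of \cite{kt}. In our normalization, weak and strong $L_p$-regularity mean $\E_p^L\ge(2/p^*)\E_2^L$ and $\E_p^L\ge(4/pp')\E_2^L$, respectively.

\begin{cor}
Let $1<p<\infty$ with $p\ne2$. On matrix algebras:
\begin{enumerate}[{\rm i)}]
\item there is a primitive generator which is not weakly $L_p$-regular;
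\item there is a primitive KMS-symmetric generator which is not strongly $L_p$-regular;
\item every KMS-symmetric generator is weakly $L_p$-regular.
\end{enumerate}
\end{cor}

\begin{proof}
For $0<s<1/2$ we have
$$\tan(\pi s/2)<2s<\sin\pi s<4s(1-s).$$
The first two inequalities follow from convexity and concavity. The last follows from the product formula for $\cos(\pi v/2)$ with $v=1-2s$. Apply Theorem \ref{SV} with $s=1/p^*$.
\end{proof}

For a classical symmetric semigroup, ${\rm LS}(\alpha)$ implies that the entropy decays at rate $4\alpha$. In the noncommutative case the number $4$ becomes $\pi$.

\begin{cor}\label{decay}
Let $(T_t)$ be a Markov semigroup on a matrix algebra satisfying ${\rm LS}(\alpha)$. Then for every state $\rho$
$$S(T_{t*}\rho)\le e^{-2\alpha t}S(\rho).$$
If the semigroup is KMS-symmetric, then
$$S(T_{t*}\rho)\le e^{-\pi\alpha t}S(\rho).$$
The constants $2$ and $\pi$ are optimal.
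\end{cor}

\begin{proof}
Decay at rate $\gamma\alpha$ for all states is equivalent to $I\ge\gamma\alpha S$ on faithful states. By Lemma \ref{LSp}, $\E^L_{1/s}\ge\alpha c(s)S$. Dividing by $s$ and letting $s\to0$, we get this inequality with $\gamma=c'(0)$.

Conversely, Proposition \ref{examples} shows that a universal constant $\gamma$ is at most $a'(0)/m(a)$ whenever $a(0)=0$. For the first two functions in \eqref{three}, this ratio tends to $\pi$ and to $2$ as $\kappa\to0$.
\end{proof}

Say that the entropy decays {\it completely} at rate $\beta$ if the following holds for all $k$ and all states $\rho$ on $M\otimes M_k$, with second marginal $\tau$. The entropy of $(T_{t*}\otimes{\rm id})\rho$ relative to $D\otimes\tau$ is at most $e^{-\beta t}$ times that of $\rho$.

Gao and Rouz\'e \cite{gr} proved that primitive GNS-symmetric semigroups on matrix algebras always have this property for some $\beta>0$. Under KMS symmetry it can fail, so Corollary \ref{decay} has no complete version. The proof is again in the spirit of \cite{ps,xu}: tensoring with an eigenoperator of extreme weight turns a complete inequality into a one-sided one. The generator below describes an atom in a squeezed reservoir \cite{gard}. Semigroups with a KMS gap but no GNS gap were found in the Gaussian setting in \cite{fpsu}.

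\begin{prop}
{\rm i)} On a matrix algebra, complete decay at rate $\beta$ implies
$$\beta\,\f(x^*x)\le2\re\f(x^*Lx)\qquad\text{whenever }\f(x)=0.$$

{\rm ii)} Let $r>1$ and $V=re_{12}+r^{-1}e_{21}\in M_2$, and put
$$Lx=\tfrac12(V^*Vx+xV^*V)-V^*xV.$$
Then $e^{-tL}$ is KMS-symmetric and satisfies ${\rm LS}(\alpha)$ for some $\alpha>0$. Its entropy does not decay completely at any positive rate.
\end{prop}

\begin{proof}
i) Let $\tau=(1+\nu)^{-1}{\rm diag}(1,\nu)$ with $\nu>0$, and let $X=Dx^*$. Consider
$$\rho=D\otimes\tau+\e(X\otimes e_{12}+X^*\otimes e_{21}).$$
As $\Tr X=0$, the second marginal of $\rho$ is $\tau$. The derivative of the logarithm at $D\otimes\tau$ sends $X\otimes e_{12}$ to $J_\nu X\otimes e_{12}$. In an eigenbasis of $D$, the map $J_\nu$ is the Schur multiplier with entries
$$(1+\nu)\,\frac{\log d_i-\log(\nu d_j)}{d_i-\nu d_j}\,.$$
Differentiate the decay inequality at $t=0$ and keep the terms of order $\e^2$. This gives
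$$\beta\Tr(X^*J_\nu X)\le2\re\Tr\big(X^*L(J_\nu X)\big).$$
As $\nu\to0$, we have $J_\nu X/\log(1/\nu)\to D^{-1}X=x^*$. Hence $\beta\f(x^*x)\le2\re\f(L(x^*)x)$, which is the assertion.

ii) Let $D$ be proportional to ${\rm diag}(r^4,1)$, and let $B=e_{12}+e_{21}$. Then $V=D^{1/4}BD^{-1/4}$ and $V^*V={\rm diag}(r^{-2},r^2)$. So
$$\LL(x)=\tfrac12(V^*Vx+xV^*V)-BxB.$$
This operator is selfadjoint. On diagonal matrices it has eigenvalues $0$, with eigenvector $D^{1/2}$, and $r^2+r^{-2}$. On off-diagonal matrices it has eigenvalues $\frac12(r^2+r^{-2})\pm1>0$. Thus the semigroup preserves $D$, is KMS-symmetric, and has a spectral gap $\gamma>0$. With $\theta=\Tr(\rho^{1/2}D^{1/2})\in[0,1]$ we get
$$\E_2^L(\rho)\ge\gamma(1-\theta^2)\ge\tfrac\gamma2\,\|\rho^{1/2}-D^{1/2}\|_2^2.$$
Lemma \ref{hell} now gives ${\rm LS}(\alpha)$ for some $\alpha>0$.

Finally, $L(x^*)x+x^*L(x)-L(x^*x)=[x,V]^*[x,V]$, so $2\re\f(x^*Lx)=\f(|[x,V]|^2)$. This vanishes for $x=V$, while $\f(V)=0$ and $\f(V^*V)>0$. By i), $\beta\le0$.
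\end{proof}

The optimality of $c$ in Theorem \ref{Gross} was obtained by letting $q$ tend to $p$. We have not settled the following finer question.

\begin{pb}
For fixed $1<p<q<\infty$, is the time in \eqref{HC} the best possible?
\end{pb}

The last proposition also suggests a characterization of complete decay.

\begin{pb}
Suppose that a Markov semigroup on a matrix algebra satisfies $\beta\f(x^*x)\le2\re\f(x^*Lx)$ for some $\beta>0$ and all $x$ with $\f(x)=0$. Does its entropy decay completely at some positive rate?
\end{pb}

\end{document}
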